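\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Four-colouring the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that uniform proper $4$-colourings of $\Z^2$ have exactly one Gibbs measure, and that the influence of an arbitrary boundary condition decays exponentially with distance. The same holds for the four-state antiferromagnetic Potts model at every temperature, with constants that do not depend on the temperature. This confirms a long-standing prediction. The statement is false for three colours.

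As consequences, we show that a local Markov chain samples the $4$-colourings of an $N$-vertex rectangle in $O(N\log N)$ steps, whatever the boundary colours, and that for every $q\geq 4$ almost all $q$-colourings of a large subgraph of $\Z^2$ are nearly equitable.

The proof represents the $4$-colourings of any bipartite graph by a random subgraph, weighted by its number of harmonic functions modulo $2$. This subgraph is dominated by a ferromagnetic random-cluster model which, on $\Z^2$, is exactly critical. We show that the domination is strict. No computer assistance is used.
\end{abstract}

\section{Introduction and statement of results}\label{sec-intro}

Let $G=(V(G),E(G))$ be a finite bipartite graph with classes $\cE$ and $\cO$. For $f:V(G)\to\{1,\ldots,q\}$ let $m(f)$ be the number of monochromatic edges. Given $\theta\in[0,1]$, the {\em antiferromagnetic Potts model} on $G$ is the probability distribution
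$$
p_G(f)\ \propto\ \theta^{m(f)}
$$
(with $0^0=1$). The case of greatest interest is zero temperature, $\theta=0$. Then $p_G$ is uniform on the proper $q$-colourings of $G$, that is, on its $H$-colourings for $H=K_q$.

What does a typical colouring look like? When the degree is large compared with $q$, the two classes of $G$ tend to share the colours out between them. Engbers and Galvin \cite{EG}, extending an entropy argument of Kahn \cite{Kahn}, showed that on every $d$-regular bipartite graph with $d$ large the colour frequencies of a random $H$-colouring obey essentially the same bounds as on $K_{d,d}$. On the lattice $\Z^d$, with $d$ large in terms of $q$, Peled and Spinka \cite{PS} showed that one division of the colours prevails globally, so that there are many Gibbs measures. Such methods give no information when the degree is fixed and small. The basic problem there, posed explicitly in \cite{PS}, is to decide for each $q$ and $d$ whether this kind of order is present.

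The problem has remained open even in the plane. For $q=3$ there are frozen colourings of $\Z^2$, and so many Gibbs measures (see \cite{ABCMS}). Uniqueness was proved for $q\geq 7$ by Salas and Sokal \cite{SS}. The case $q=6$ is due to Achlioptas, Molloy, Moore and Van Bussel \cite{AMMV} at zero temperature, and to Goldberg, Jalsenius, Martin and Paterson \cite{GJMP} at all temperatures. For $q=4$ the results of \cite{GJMP} need $\theta$ to be bounded away from $0$. Simulations of Ferreira and Sokal \cite{FS} indicate that the four-state model stays disordered, with finite correlation length, all the way down to $\theta=0$. Very recently Platnick and Randall \cite{PR} found efficient algorithms for sampling $4$- and $5$-colourings of grid regions, the first of which relies on planarity. To our knowledge neither uniqueness nor exponential decay of correlations has been established for four colours. The aim of this paper is to prove both.

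\medskip

From now on $q=4$ unless we say otherwise. Distances and diameters in $\Z^2$ are taken in the $\ell^\infty$ norm, and $Q_r(x)$ is the set of vertices within distance $r$ of $x$. We identify a set of vertices with the subgraph that it induces.

A {\em boundary condition} for a finite $\Lambda\subseteq\Z^2$ is a map $\xi:\Z^2\setminus\Lambda\to\{1,2,3,4,*\}$, where $*$ means ``uncoloured''. Give each colouring of $\Lambda$ weight $\theta^m$, where $m$ counts the monochromatic edges with at least one end in $\Lambda$. If some weight is positive we call $\xi$ {\em admissible}, and write $p^\xi_\Lambda$ for the resulting distribution. The choice $\xi\equiv *$ gives the {\em free} distribution $p_\Lambda$. A {\em Gibbs measure} is a distribution on colourings of $\Z^2$ under which, for each finite $\Lambda$, the colouring $\xi$ outside $\Lambda$ is almost surely admissible and the conditional law inside $\Lambda$ is $p_\Lambda^\xi$. Here is our main result.

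\begin{thm}\label{thm-main}
There are absolute constants $C,c>0$ with the following property. For every $\theta\in[0,1]$, every finite $\Lambda\subseteq\Z^2$ and all admissible $\xi$ and $\xi'$, there is a coupling $(f,f')$ of $p_\Lambda^\xi$ and $p_\Lambda^{\xi'}$ such that
$$
\Pr\left(f(x)\neq f'(x)\right)\leq Ce^{-c\dist(x,\Z^2\setminus\Lambda)}\qquad\mbox{for all }x\in\Lambda.
$$
\end{thm}

\begin{cor}\label{cor-unique}
For each $\theta\in[0,1]$ there is exactly one Gibbs measure $\mu$. If the event $A$ depends on the colours in a finite set $S$, and the event $A'$ on the colours in a disjoint set $S'$, then
$$
|\mu(A\cap A')-\mu(A)\mu(A')|\leq C|S|e^{-c\dist(S,S')}\mu(A').
$$
In particular, proper $4$-colourings of $\Z^2$ have a unique measure of maximal entropy.
\end{cor}

Indeed, a Gibbs measure exists by compactness, and uniqueness follows by letting $\Lambda$ increase to $\Z^2$. For the inequality, take $\Lambda$ to be the set of vertices at distance less than $\dist(S,S')$ from $S$. The last statement holds because measures of maximal entropy are Gibbs measures \cite{BS}.

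\medskip

Our starting point is a representation that is valid on every bipartite graph. For a set $T$ of edges, say that $s\in\F_2^{V(G)}$ is {\em $T$-harmonic} if
$$
\sum_{y:\,xy\in T}(s_x+s_y)=0\qquad\mbox{for every vertex }x.
$$
Let $h(T)$ be the dimension of the space of $T$-harmonic functions, and let $\kappa(T)$ be the number of components of $(V(G),T)$. Set
$$
u=\frac{1-\theta}{1+\theta},\qquad \pi_G(T)\ \propto\ u^{|T|}2^{h(T)},\qquad \phi_{G,w}(T)\ \propto\ w^{|T|}4^{\kappa(T)}.
$$
The last of these is the {\em random-cluster measure} associated with the four-state {\em ferromagnetic} Potts model. We write $x\leftrightarrow y$ if $x$ and $y$ lie in the same component.

\begin{thm}\label{thm-compare}
For every finite bipartite graph $G$, the distribution $\pi_G$ is stochastically dominated by $\phi_{G,2u}$. Moreover, for all vertices $x$ and $y$,
$$
\left|p_G(f(x)=f(y))-\tfrac14\right|\leq\tfrac34\,\pi_G(x\leftrightarrow y)\leq\tfrac34\,\phi_{G,2u}(x\leftrightarrow y).
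$$
\end{thm}

On $\Z^2$ the critical value of $w$ is exactly $2$. So Theorem \ref{thm-compare} compares the antiferromagnet with a subcritical model when $\theta>0$, but only with the critical model when $\theta=0$. The next theorem shows that the comparison is strict. For disjoint finite sets $F$ and $\eta$ of edges, let $\pi_F^\eta$ be the distribution on subsets $T$ of $F$ that is proportional to $u^{|T|}2^{h(T\cup\eta)}$. (Here $h$ may be computed on any finite vertex set containing all these edges.)

\begin{thm}\label{thm-strict}
There are absolute constants $C,c>0$ such that the following holds for all $u\in[0,1]$. Let $F$ be a finite set of edges of $\Z^2$ and $X$ a finite set of vertices. Let $\eta$ and $\eta'$ be sets of edges outside $F$, all of whose ends lie in $X$. Then there is a coupling $(T,T')$ of $\pi_F^\eta$ and $\pi_F^{\eta'}$, together with a random set $I\supseteq X$, such that
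\begin{enumerate}
\item no edge of $T\cup T'$ has exactly one end in $I$;
\item $T$ and $T'$ agree on all edges with no end in $I$;
\item $\Pr(z\in I)\leq Ce^{-c\dist(z,X)}$ for every $z$.
\end{enumerate}
\end{thm}

Engbers and Galvin showed that for even $q$ a typical $q$-colouring of a regular bipartite graph of large degree is nearly equitable. Theorems \ref{thm-compare} and \ref{thm-strict} give a bounded-degree counterpart. It includes odd $q$, and it applies to $\cE$ and $\cO$ separately.

\begin{cor}\label{cor-equitable}
For each $q\geq4$ there is a constant $C_q$ such that for every $\theta$, every finite subgraph $G$ of $\Z^2$ and all $x,y\in V(G)$,
$$
\left|p_G(f(x)=f(y))-1/q\right|\leq C_qe^{-c\dist(x,y)},
$$
with $c>0$ absolute. Moreover, for each $S\subseteq V(G)$ and each colour $k$, the quantity $|f^{-1}(k)\cap S|$ has mean $|S|/q$ and variance at most $C_q|S|$.
\end{cor}

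The representation is designed for the free distribution, and further ideas are needed to reach Theorem \ref{thm-main}. We show that, whatever the boundary condition, the representation is exactly free outside a certain random set $W$ attached to the boundary. It then remains to see that $W$ is thin. For this we prove that a local event which is exponentially unlikely under the free distribution is exponentially unlikely under {\em every} boundary condition (Lemma \ref{lem-rare}).

\medskip

Our last result concerns sampling. By a {\em rectangle} we mean a product of two intervals of $\Z$, each with at least two points. Given a rectangle $R$ with a boundary condition, the {\em $L$-block dynamics} picks uniformly one of the $L\times L$ boxes that meet $R$ in a rectangle, and resamples that rectangle given all other colours.

\begin{thm}\label{thm-dynamics}
There is an absolute constant $L$ such that the following holds for every $\theta\in[0,1]$, every rectangle $R$ with $N$ vertices and every boundary condition $\xi$. After $k$ steps from any initial colouring, the $L$-block dynamics is within total variation distance $Ne^{-k/(2N)}$ of $p_R^\xi$.
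\end{thm}

We do not treat single-site dynamics, whose mixing time for four colours is left open in \cite{PR}. Nor do we prove uniqueness for $q=5$, where we obtain only Corollary \ref{cor-equitable}.

\medskip

Several ingredients have precedents. The number $h(T)-\kappa(T)$ is the dimension of the bicycle space of $T$. At the level of partition functions our representation follows from the evaluation of the Tutte polynomial at $(-1,-1)$ by Rosenstiehl and Read \cite{RR}, and for plane graphs it is a relative of a formula of Penrose \cite{Penrose}. Its probabilistic form combines the embedded Ising model of Wang, Swendsen and Koteck\'y \cite{WSK} with the even-subgraph coupling of Grimmett and Janson \cite{GJ}. Coupling two systems beneath one random-cluster configuration is an idea found in \cite{Newman,AC}, and Lemma \ref{lem-move} is a strict inequality of the kind proved in \cite{BGK}. Lemma \ref{lem-conc} is a version of the blowing-up property \cite{MS,vdBS}. The proof of Theorem \ref{thm-dynamics} adapts an argument of Martinelli, Olivieri and Schonmann \cite{MOS} to hard constraints.

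We prove Theorem \ref{thm-compare} in Section \ref{sec-compare}, and Theorem \ref{thm-strict} and Corollary \ref{cor-equitable} in Section \ref{sec-strict}. Theorems \ref{thm-main} and \ref{thm-dynamics} are proved in Sections \ref{sec-main} and \ref{sec-dynamics}. Throughout, $C$ and $c$ denote positive constants that may change from line to line. They never depend on $\theta$.

\section{Proof of Theorem \ref{thm-compare}}\label{sec-compare}

Identify the colours with $\F_2^2$, and encode a colouring $f$ by $s,t\in\F_2^{V(G)}$ through
$$
f(x)=(s_x,t_x)\ \mbox{ for }x\in\cE,\qquad f(x)=(s_x+1,t_x+1)\ \mbox{ for }x\in\cO.
$$
An edge $xy$ is monochromatic exactly when $s_x\neq s_y$ and $t_x\neq t_y$. Let $D=D(s)$ be the set of edges $xy$ with $s_x\neq s_y$. Then $s$ is $T$-harmonic exactly when $T\cap D$ is {\em even}, meaning that all of its degrees are even.

Consider the following construction.
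\begin{enumerate}
\item[(i)] Choose $T$ according to $\pi_G$.
\item[(ii)] Choose $s$ uniformly from the $T$-harmonic functions. This amounts to an independent choice on each component of $T$.
\item[(iii)] Let $B$ contain each edge of $G$ independently with probability $u$, and set $K=D\cap(T\cup B)$.
\item[(iv)] Choose $t$ uniformly from the functions that are constant on the components of $K$.
\end{enumerate}
We write $P_G$ for the joint law of all these objects.

\begin{lemma}\label{lem-rep}
Under $P_G$ the colouring $f$ has law $p_G$. Given $f$, the pair $(K,T)$ has the following law. Each edge $xy\in D$ with $t_x=t_y$ lies in $K$ independently with probability $1-\theta$. Then $T\cap D$ is a uniformly chosen even subgraph of $K$, and each edge outside $D$ lies in $T$ independently with probability $u/(1+u)$.
\end{lemma}

\begin{proof}
The law of $(T,s,K,t)$ is supported on the tuples for which $K\subseteq D$, $T\cap D$ is an even subgraph of $K$, and $t$ is constant on the components of $K$. On these it is proportional to
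$$
u^{|T\setminus D|}\,u^{|K|}(1-u)^{|D\setminus K|}\,2^{-\kappa(K)}.
$$
This gives the stated conditional law of $T$. Since $K$ has $2^{|K|-|V(G)|+\kappa(K)}$ even subgraphs, summing over $T$ leaves a constant multiple of
$$
(1+u)^{|E(G)\setminus D|}(2u)^{|K|}(1-u)^{|D\setminus K|}.
$$
As $2u/(1+u)=1-\theta$, this gives the conditional law of $K$. When we sum over $K$, each monochromatic edge contributes $1-u$ and each other edge contributes $1+u$. The ratio of these is $\theta$.
\end{proof}

The density of $\pi_G$ with respect to $\phi_{G,2u}$ is proportional to
$$
\rho(T)=2^{h(T)-|T|-2\kappa(T)}.
$$

\begin{lemma}\label{lem-rho}
For $e=xy\notin T$ we have $\rho(T)/4\leq\rho(T+e)\leq\rho(T)$. If $x\leftrightarrow y$ in $T$ and some $T$-harmonic function takes different values at $x$ and $y$, then $\rho(T+e)=\rho(T)/4$.
\end{lemma}

\begin{proof}
A function with $s_x=s_y$ is $T$-harmonic if and only if it is $(T+e)$-harmonic. Hence $|h(T+e)-h(T)|\leq1$.

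Suppose that $g$ is $T$-harmonic and $g_x\neq g_y$. For any $(T+e)$-harmonic $s$,
$$
0=\sum_{ab\in T+e}(g_a+g_b)(s_a+s_b)=s_x+s_y.
$$
The first equality uses the harmonicity of $s$, and the second uses that of $g$. So in this case $h(T+e)=h(T)-1$.

If $x$ and $y$ are in different components of $T$, we may take $g$ to be the indicator of one of them. Then $h$ and $\kappa$ both drop by $1$, and $\rho$ is unchanged. Otherwise $\kappa$ is unchanged, and $\rho$ is multiplied by $2^{h(T+e)-h(T)-1}$.
\end{proof}

Since $\rho$ is decreasing, the FKG inequality for $\phi_{G,2u}$ shows that $\phi_{G,2u}$ dominates $\pi_G$. Next, $p_G$ is invariant under exchanging $s$ and $t$, so steps (iv) and (ii) give
\begin{equation}\label{eq-KT}
P_G(x\leftrightarrow y\mbox{ in }K)=\E(-1)^{t_x+t_y}=\E(-1)^{s_x+s_y}\leq\pi_G(x\leftrightarrow y).
\end{equation}
Finally, the indicator of $f(x)=f(y)$ is the average of $\chi(f(x)+f(y))$ over the four characters $\chi$ of $\F_2^2$. By the symmetry between colours the three non-trivial characters have the same expectation, which is $\pm\E(-1)^{s_x+s_y}$. Theorem \ref{thm-compare} follows.

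\section{Proof of Theorem \ref{thm-strict} and Corollary \ref{cor-equitable}}\label{sec-strict}

We use random-cluster measures $\phi(\omega)\propto4^{\kappa(\omega)}\prod_{e\in\omega}w_e$ on finite multigraphs, with weights $w_e$ that may vary from edge to edge. Edges of $\omega$ are called {\em open}, $\omega_e$ is the indicator that $e$ is open, and $\preceq$ denotes stochastic domination. Here are the basic facts that we need (see \cite[Chapters 3 and 4]{Grimmett}).
\begin{itemize}
\item Conditioning an edge to be open or closed amounts to contracting or deleting it.
\item Given all other edges, the odds that $e$ is open are $w_e$ if its ends are otherwise connected, and $w_e/4$ if they are not.
\item $\phi$ satisfies the FKG inequality, and it increases stochastically when weights are raised or vertices are identified.
\end{itemize}
We also need one deep result, due to Beffara and Duminil-Copin \cite{BDC} and, in this form, to Duminil-Copin, Raoufi and Tassion \cite{DRT}. Let $\phi^1_{n,w}$ be the measure on $Q_n(0)$ with all weights equal to $w$ and with the set $\partial Q_n$ of vertices of norm $n$ identified to a point. Then for each $w<2$ there are $C_w,c_w>0$ such that
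\begin{equation}\label{eq-sharp}
\phi^1_{n,w}(0\leftrightarrow\partial Q_n)\leq C_we^{-c_wn}\qquad\mbox{for all }n.
\end{equation}

For a function $g$ set $J_e(g)=\phi(g\mid\omega_e=1)-\phi(g\mid\omega_e=0)$. If $g$ and $g'$ are increasing then
\begin{equation}\label{eq-cov}
\Cov(g,g')\geq\Cov(g,\omega_e)\,J_e(g')
\end{equation}
and
\begin{equation}\label{eq-infl}
J_e(g')\geq\phi\big(g'(\omega+e)-g'(\omega)\mid\omega_e=0\big).
\end{equation}
To see (\ref{eq-cov}), note that its right-hand side is the covariance of the conditional expectations given $\omega_e$, while the conditional covariances are non-negative by FKG. Inequality (\ref{eq-infl}) holds because the law of the other edges given $\omega_e=1$ dominates their law given $\omega_e=0$.

To {\em weaken an edge by $\eps$} is to multiply its weight by $1-\eps$. Our first lemma lets us move a weakening from one edge to others nearby.

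\begin{lemma}\label{lem-move}
For each $k$ and each $\eps\in(0,1/4]$ there is an $\eps'\in(0,\eps]$ with the following property. Suppose that all weights are in $[1,2]$ and that at most one vertex has degree greater than $4$. Let $e$ be an edge, and let $S$ be a set of at most $k$ edges, each of which lies with $e$ on a cycle of length at most $k$. Then the measure obtained by weakening $e$ by $\eps$ is dominated by the measure obtained by weakening every edge of $S$ by $\eps'$.
\end{lemma}

\begin{proof}
For $\tau\in[0,1]$, multiply $w_e$ by $(1-\eps)^{1-\tau}$ and multiply the weight of each edge of $S$ by $(1-\eps')^\tau$. All weights stay in $[1/2,2]$. For increasing $g$, the derivative of $\phi(g)$ with respect to $\tau$ is
$$
|\log(1-\eps)|\Cov(g,\omega_e)-|\log(1-\eps')|\sum_{e'\in S}\Cov(g,\omega_{e'}).
$$
By (\ref{eq-cov}), this is non-negative for small enough $\eps'$, provided that $J_{e'}(\omega_e)\geq c(k)>0$ for all $e'\in S\setminus\{e\}$.

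We have $J_{e'}(\omega_e)=J_{e'}(g')$, where $g'$ is the conditional probability that $e$ is open given all other edges. Take a short cycle through $e$ and $e'$. Consider the event that its other edges are open, and that every edge off the cycle which meets a cycle vertex of degree at most $4$ is closed. This event has probability at least $c(k)$ given $\omega_{e'}=0$. When it occurs, the ends of $e$ are connected without $e$ if and only if $e'$ is open, so opening $e'$ raises $g'$ by at least an absolute constant. Now apply (\ref{eq-infl}).
\end{proof}

A {\em domino} is a translate of $\{0,1,2\}\times\{0,1\}$ by an element of $4\Z^2$. It has seven edges, forming a hexagon and a {\em middle edge}. Any two of these lie on a common cycle, and no edge of $\Z^2$ meets two dominoes. Dominoes are the source of strictness.

\begin{lemma}\label{lem-domino}
There is an absolute $\eps_1\in(0,1/4]$ with the following property. Let $U$ be a domino and $e$ one of its edges. Let $F_0$ be a set of edges meeting $U$ that includes all seven edges of $U$. Let $\eta$ be a finite set of edges outside $F_0$ that covers at most one vertex of $U$. Let $\phi$ be the random-cluster measure on $F_0$ with weights $2$ and with each component of $\eta$ contracted, and let $\phi'$ be obtained from it by weakening $e$ by $\eps_1$. Then $\pi_{F_0}^\eta\preceq\phi'$ for all $u\in[0,1]$.
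\end{lemma}

\begin{proof}
The density of $\pi_{F_0}^\eta$ with respect to $\phi$ is proportional to
$$
r(\omega)=u^{|\omega|}\rho(\omega\cup\eta)/\rho(\eta).
$$
By Lemma \ref{lem-rho} this is decreasing and takes values in $[0,1]$. We claim that $r(\omega)-r(\omega+e)\geq c$ for some $\omega$ not containing $e$. If $u\leq1/2$, take $\omega=\emptyset$.

If $u>1/2$, let $\omega$ consist of the other six edges of $U$. This graph is connected and has a unique cycle, which has even length. Let $g:U\to\F_2$ change value across each edge of the cycle and across no other edge of $\omega$. Add a constant so that $g$ vanishes at the vertex covered by $\eta$, if there is one, and extend $g$ by zero outside $U$. Then $g$ is $(\omega\cup\eta)$-harmonic. The ends of $e$ are joined by a path in $\omega$ that uses three edges of the cycle if $e$ is the middle edge, and one edge of the cycle otherwise. So $g$ takes different values at the ends of $e$. Lemma \ref{lem-rho} now gives $r(\omega+e)\leq r(\omega)/4$ and $r(\omega)\geq8^{-6}$, which proves the claim.

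Since $|F_0|\leq17$, the claim and (\ref{eq-infl}) give $J_e(-r)\geq c_0$ for an absolute $c_0>0$. For any increasing function $g'$ of $\omega$, (\ref{eq-cov}) now yields
$$
\phi(g')-\pi_{F_0}^\eta(g')=\frac{\Cov(g',-r)}{\phi(r)}\geq c_0\Cov(g',\omega_e).
$$
On the other hand,
$$
\phi(g')-\phi'(g')=\frac{\eps_1\Cov(g',\omega_e)}{1-\eps_1\phi(\omega_e)}\leq2\eps_1\Cov(g',\omega_e).
$$
So we may take $\eps_1=\min\{c_0/2,1/4\}$.
\end{proof}

We turn to Theorem \ref{thm-strict}, and may assume that $X\neq\emptyset$. Let $\eps_2$ be the number that Lemma \ref{lem-move} provides for $\eps=\eps_1$ and $k=6$.

We reveal edges of $F$ one at a time, in $T$, in $T'$, and in a third configuration $\omega\supseteq T\cup T'$. At each stage $I$ consists of $X$ and the ends of all revealed edges that lie in $\omega$. We only reveal edges that meet $I$, and we stop when all such edges have been revealed.

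Call a domino {\em intact} if its seven edges are in $F$ and it does not meet $I$. The {\em reference measure} is the random-cluster measure on the unrevealed edges in which $I$ is contracted to a point and all weights are $2$, except that the middle edge of each intact domino is weakened by $\eps_2$.

There is one exception to this rule. Suppose that the last step added to $I$ a vertex $x$ of a domino that was intact until then. We choose an edge $e$ of that domino at $x$, weaken it by $\eps_1$ in the reference measure, and reveal it next. This step cannot bring any other domino into contact with $I$. At all other stages the next edge is chosen by an arbitrary fixed rule.

\medskip

We claim that at every stage the conditional law of $T$ on the unrevealed edges is dominated by the reference measure, and likewise for $T'$. Partition the unrevealed edges into parts as follows. For each domino containing a weakened edge, the unrevealed edges that meet it form one part. All other edges form singletons.

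Fix a part, and fix two configurations on the other unrevealed edges, one for $T$ and a larger one for the reference measure. All ends of $\eta$, and of the revealed edges of $T$, lie in $I$. So every connection made by the first configuration is also made by the second. The two conditional laws on the part are therefore ordered. For a singleton this follows from Lemma \ref{lem-rho}. For a domino it follows from Lemma \ref{lem-domino} and $\eps_2\leq\eps_1$, since the domino has at most one vertex in $I$. Thus the two Markov chains that resample one part at a time can be coupled so as to stay ordered. Start the first in its stationary law and the second with all edges open. Letting time tend to infinity proves the claim.

We may therefore reveal the next edge using a single uniform random variable. We give it its correct conditional probabilities of lying in $T$ and in $T'$, and its probability under the reference measure of lying in $\omega$. This keeps $T\cup T'\subseteq\omega$.

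When the process stops, statement 1 holds and no unrevealed edge meets $I$. As $h$ is additive over components, $T$ and $T'$ then have the same conditional law on the unrevealed edges. We choose them to be equal there, which gives statement 2.

\medskip

For statement 3, let $M_j$ be the probability that $z$ is connected to $I$ under the reference measure at stage $j$. Revealing an edge and conditioning on its state preserves the expectation of this probability. The conditioned measure is the next reference measure, except when an intact domino has just been met. In that case a weakening of its middle edge by $\eps_2$ is replaced by a weakening of $e$ by $\eps_1$, and by Lemma \ref{lem-move} this makes the measure smaller. So $(M_j)$ is a supermartingale. Its final value is the indicator of $z\in I$, and hence $\Pr(z\in I)\leq M_0$.

Let $n=\dist(z,X)-1$, which we may assume is large. Initially every domino in $Q_n(z)$ either is intact or has an edge missing from $F$, and a missing edge may be viewed as having weight $0$. By monotonicity, $M_0$ is at most the probability that $z$ is connected to the boundary of $Q_n(z)$ in the following measure on $Q_n(z)$. The boundary is identified to a point, and all weights are $2$, except that one edge of each domino contained in $Q_{n-10}(z)$ is weakened by $\eps_2$.

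Assign each edge of $Q_{n-20}(z)$ to a nearest domino. Rectangles are $2$-connected, so each edge lies on a cycle of bounded length with the weakened edge of its domino. Apply Lemma \ref{lem-move} to each domino in turn. This gives a larger measure in which every edge of $Q_{n-20}(z)$ is weakened by an absolute constant $\eps_3>0$. By monotonicity once more,
$$
M_0\leq\phi^1_{n-20,\,2(1-\eps_3)}(0\leftrightarrow\partial Q_{n-20}).
$$
Statement 3 follows from (\ref{eq-sharp}), and Theorem \ref{thm-strict} is proved.

\medskip

Now let $G$ be any finite subgraph of $\Z^2$. Taking $F=E(G)$, $X=\{y\}$ and $\eta=\eta'=\emptyset$, and using (\ref{eq-KT}), we get
\begin{equation}\label{eq-tails}
P_G(x\leftrightarrow y\mbox{ in }K)\leq P_G(x\leftrightarrow y\mbox{ in }T)\leq Ce^{-c\dist(x,y)}.
\end{equation}
Together with Theorem \ref{thm-compare}, this gives the first part of Corollary \ref{cor-equitable} for $q=4$.

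For general $q\geq 4$, let $\gamma$ take the value $1$ on colour $1$, the value $-1$ on colour $2$, and the value $0$ on all other colours. By symmetry,
$$
\E\,\gamma(f(x))\gamma(f(y))=\frac2{q-1}\left(p_G(f(x)=f(y))-\frac1q\right).
$$
Condition on the colour classes $5,\ldots,q$. What remains is the four-state model on a subgraph of $G$, so the left-hand side is at most $Ce^{-c\dist(x,y)}$ in absolute value. The covariance of the events $f(x)=k$ and $f(y)=k$ is $(p_G(f(x)=f(y))-1/q)/q$. Summing over $x,y\in S$ bounds the variance, and completes the proof of the corollary.

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

We first make the construction of Section \ref{sec-compare} local. Attach independent uniform $[0,1]$ {\em labels} to $\Z^2$, two to each vertex and one to each edge. In step (ii), choose $s$ on each component of $T$ by a fixed rule, using the first label of the component's lexicographically first vertex. Use the edge labels in step (iii). In step (iv), use the second label of the first vertex of each component of $K$.

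Say that $x$ is {\em $r$-tame} if every component of $T$ or of $K$ that meets $Q_r(x)$ has diameter less than $r/3$. By (\ref{eq-tails}), for every finite subgraph $G$ of $\Z^2$,
\begin{equation}\label{eq-tame}
P_G(x\mbox{ is not $r$-tame})\leq Ce^{-cr}.
\end{equation}

\begin{lemma}\label{lem-local}
Let $r\geq12$. Run steps (ii)--(iv) with the same labels on two graphs containing $Q_r(x)$, starting from sets $T$ and $T'$ that agree on $Q_r(x)$. If $x$ is $r$-tame in the second construction, then $x$ gets the same colour in both.
\end{lemma}

\begin{proof}
The components of $T'$ that meet $Q_{r/2}(x)$ lie in $Q_{r-1}(x)$, so they are also components of $T$. Hence $s=s'$ and $K=K'$ on $Q_{r/2}(x)$. The component of $x$ in $K'$ lies in $Q_{r/2-1}(x)$, so it is also a component of $K$. Hence $t_x=t'_x$.
\end{proof}

Next we need a way of repairing colourings. A $4$-cycle can be properly coloured from any lists of size $2$. (If the lists are all equal, alternate. Otherwise give some vertex a colour missing from a neighbour's list, and go round the cycle, ending at that neighbour.) Each vertex of a $2\times2$ square in $\Z^2$ has two neighbours outside the square. This gives the following fact.
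\begin{equation}\label{eq-repair}
\begin{minipage}{0.82\textwidth}
Whatever the colours around it, a $2\times2$ square can be recoloured so that no edge meeting it is monochromatic.
\end{minipage}
\end{equation}
Call a function on colourings of a rectangle $R$ {\em interior} if it depends only on the vertices at distance at least $3$ from $\Z^2\setminus R$.

\begin{lemma}\label{lem-energy}
Every boundary condition for a rectangle $R$ is admissible. If $\xi$ and $\xi'$ differ at $k$ of the vertices adjacent to $R$, and $g\geq0$ is interior, then $p_R^\xi(g)\leq2^{16k}p_R^{\xi'}(g)$.
\end{lemma}

\begin{proof}
Let $\xi$ and $\xi'$ differ at a single vertex, and let $S\subseteq R$ be a $2\times2$ square containing its neighbour in $R$. Fix the colours on $R\setminus S$, and sum the weight of the edges meeting $S$ over all colourings of $S$. By (\ref{eq-repair}) the result lies in $[1,2^8]$, under either boundary condition. So the two total weights differ by a factor of at most $2^8$, and so do the two weighted sums of $g$. Both statements follow by changing one vertex at a time, since $\xi\equiv*$ is admissible.
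\end{proof}

A function of a colouring is {\em $b$-Lipschitz} if changing one colour changes its value by at most $b$.

\begin{lemma}\label{lem-conc}
For each $\eps>0$ there are $C_\eps,c_\eps>0$ such that for every $m\times m$ box $Q$, every interior $1$-Lipschitz function $\Phi$ and every $\xi$,
$$
p_Q^\xi\left(|\Phi-p_Q(\Phi)|>\eps m^2\right)\leq C_\eps e^{-c_\eps m^2}.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem-energy}, replacing $p_Q^\xi$ by $p_Q$ costs a factor of at most $2^{64m}$. So it is enough to treat $p_Q$. Fix a large $\ell$, depending on $\eps$, and put $r=\sqrt\ell$. Pack $Q$ with disjoint $\ell\times\ell$ {\em cells}, leaving at most $2\ell m$ vertices uncovered.

Generate $T$ according to $\pi_Q$, and the labels, one cell at a time, finishing with the edges and vertices in no cell. Let $F_j$ be the edge set of cell $j$. Given the past, the law of $T\cap F_j$ is a mixture of laws $\pi_{F_j}^\eta$. Apply Theorem \ref{thm-strict} to each of these, with $\eta'=\emptyset$ and with $X$ the set of vertices of $Q$ that are outside the cell or on its boundary. This couples $T\cap F_j$ with a set $T_j$ that has law $\pi^\emptyset_{F_j}$ and is independent of the past. Let $Y_j$ be the colouring of the cell constructed from $T_j$ and the labels. The $Y_j$ are independent. Let $Y$ be their union, with a fixed colour on the uncovered vertices.

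Call a vertex $x$ of cell $j$ {\em safe} if it is at distance more than $2r$ from the boundary of the cell, $T$ and $T_j$ agree on $Q_r(x)$, and $x$ is $r$-tame in the construction of $Y_j$. By Lemma \ref{lem-local}, $f$ and $Y$ agree at safe vertices. The number $Z_j\leq\ell^2$ of unsafe vertices in cell $j$ is known once that cell has been processed. By Theorem \ref{thm-strict} and (\ref{eq-tame}), its conditional expectation given the past is at most $\eps\ell^2/20$ if $\ell$ is large enough.

By Azuma's inequality, $f$ and $Y$ differ at no more than $\eps m^2/6$ vertices, except with probability $C_\eps e^{-c_\eps m^2}$. By the bounded differences inequality for the independent $Y_j$, we have $|\Phi(Y)-\E\Phi(Y)|\leq\eps m^2/6$ with a failure probability of the same form. Thus
$$
p_Q\left(|\Phi-\E\Phi(Y)|>\eps m^2/3\right)\leq C_\eps e^{-c_\eps m^2}.
$$
The range of $\Phi$ has length at most $m^2$, so this also gives $|p_Q(\Phi)-\E\Phi(Y)|\leq\eps m^2/2$ for large $m$. The lemma follows.
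\end{proof}

Lemma \ref{lem-energy} allows a boundary condition on a box of side $n$ to multiply probabilities by $e^{Cn}$, which would swamp the bound (\ref{eq-tails}). The next lemma shows that this does not happen near the centre of the box. Write $Q_r$ for $Q_r(0)$.

\begin{lemma}\label{lem-rare}
For each $a>0$ there is an $n_0$ such that the following holds for $n\geq n_0$. Let $g$ be a $[0,1]$-valued function of the colours in $Q_n$ with $p_{Q_{5n}}(g)\leq e^{-an}$. Then $p^\xi_{Q_{5n}}(g)\leq e^{-an/3}$ for every $\xi$.
\end{lemma}

\begin{proof}
For a colouring $f$ of $Q_{5n}$, set
$$
\Phi_r(f)=\log p^f_{Q_r}\left(g+e^{-an}\right),\qquad\Phi=\sum_{r=2n}^{3n-1}\Phi_r.
$$
The function $\Phi_r$ depends only on the vertices of norm $r+1$, and by Lemma \ref{lem-energy} it is $(16\log2)$-Lipschitz. These sets of vertices are disjoint, so $\Phi$ is $(16\log2)$-Lipschitz too. It is also interior.

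By Jensen's inequality and the Markov property, $p_{Q_{5n}}(\Phi_r)\leq\log(2e^{-an})$. Hence $p_{Q_{5n}}(\Phi)\leq-an^2+n\log2$. Lemma \ref{lem-conc} now shows that $\Phi\leq-an^2/2$, except on an event of $p^\xi_{Q_{5n}}$-probability at most $C_ae^{-c_an^2}$. Outside that event, $\Phi_r\leq-an/2$ for some $r$. Conditioning on the colours outside $Q_r$ gives
$$
p^\xi_{Q_{5n}}\left(g\,\mathbf 1_{\{\Phi_r\leq-an/2\}}\right)\leq e^{-an/2}.
$$
So $p^\xi_{Q_{5n}}(g)\leq C_ae^{-c_an^2}+ne^{-an/2}$.
\end{proof}

We can now prove Theorem \ref{thm-main}. It is enough to couple $p_\Lambda^\xi$ with the free distribution $p_\Lambda$, since two such couplings can be glued along their common marginal. Let $\partial$ be the set of vertices outside $\Lambda$ that are adjacent to $\Lambda$ and coloured by $\xi$. Let $G$ be the graph on $\Lambda\cup\partial$ whose edges are those with at least one end in $\Lambda$. Let $P^\xi$ be $P_G$ conditioned on the event that $f=\xi$ on $\partial$. Under $P^\xi$, the colouring of $\Lambda$ has law $p^\xi_\Lambda$.

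Let $W_0$ be the union of the components of $K$ that meet $\partial$. Let $W$ be the union of the components of $T$ that contain a vertex of $W_0$ or a neighbour of $W_0$. Let $\cD$ record $W$, the values of $s$ on $W$, and the states in $T$ and in $B$ of all edges meeting $W$.

\begin{lemma}\label{lem-free}
Under $P^\xi$, given $\cD$, the triple $(T,s,B)$ on $G-W$ has the same law as under $P_{G-W}$. Given all of $(T,s,B)$, the values of $t$ on the components of $K$ that miss $\partial$ are independent and uniform.
\end{lemma}

\begin{proof}
Every edge meeting $W_0$ has both ends in $W$, so $\cD$ determines whether it is in $K$. It follows that any triple that agrees with the recorded values of $s$, $T$ and $B$ has the same $W_0$ and the same $W$. So conditioning on $\cD$ is just conditioning on these values. No edge of $T$ leaves $W$, and under $P_G$ the law of $(T,s)$ is proportional to $u^{|T|}$ on the pairs with $s$ being $T$-harmonic. This weight factorizes over $W$ and its complement, which gives the first statement with $P_G$ in place of $P^\xi$.

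Given $(T,s,B)$, the probability that $f=\xi$ on $\partial$ depends only on the values of $s$ on $\partial$ and on the components of $K$ that meet $\partial$. It is therefore a function of $\cD$, and the first statement survives the conditioning. The second statement is immediate from step (iv).
\end{proof}

\begin{lemma}\label{lem-thin}
For all $x\in\Lambda$ we have $P^\xi(x\in W)\leq Ce^{-c\dist(x,\Z^2\setminus\Lambda)}$.
\end{lemma}

\begin{proof}
Let $n$ be the largest integer with $Q_{5n}(x)\subseteq\Lambda$. We may assume that $n$ is large. Let $A_1$ be the event that $K$ contains a path inside $Q_n(x)$ of diameter at least $n/4$. Let $A_2$ be the event that $T$ contains a path from $x$ that leaves $Q_{n/2}(x)$. If $x\in W$ and $A_2$ fails, then some vertex of $Q_{n/2+1}(x)$ is joined to $\partial$ in $K$, and so $A_1$ occurs. It therefore suffices to bound $P^\xi(A_1\cup A_2)$.

Let $g(f)$ be the conditional probability of $A_1\cup A_2$ given $f$, as described in Lemma \ref{lem-rep}. This is the same under $P^\xi$ as under $P_G$. The conditional law of $K$ on $Q_n(x)$ depends only on the colours in $Q_n(x)$. If $A_1$ fails, the components of $K$ that meet $Q_{n/2+1}(x)$ lie inside $Q_{n-1}(x)$, and a uniform even subgraph of $K$ is chosen independently on different components. So $g$ is a function of the colours in $Q_n(x)$ alone, and it is the same function for every graph that contains $Q_n(x)$.

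By (\ref{eq-tails}), applied to the graph $Q_{5n}(x)$, we have $p_{Q_{5n}(x)}(g)\leq e^{-an}$ for an absolute $a>0$. Condition on the colours outside $Q_{5n}(x)$ and apply Lemma \ref{lem-rare}. This gives $P^\xi(A_1\cup A_2)=p_\Lambda^\xi(g)\leq e^{-an/3}$.
\end{proof}

To construct the coupling, first sample $\cD$ under $P^\xi$, and let $F=E(G-W)$. Sample the edges of $T'$ in $E(\Lambda)\setminus F$ from their marginal law under $\pi_\Lambda$, and call the resulting set $\eta'$. Then sample $T$ and $T'$ on $F$ using Theorem \ref{thm-strict}, with $\eta=\emptyset$ and with $X$ consisting of $W$ and its neighbours.

Now take one independent set of labels. Construct $f'$ from $T'$ and the labels, so that $f'$ has law $p_\Lambda$. For $f$, use the same labels to choose $s$ and $B$ on $G-W$, and to choose $t$ on the components of $K$ that miss $\partial$. Everything else is determined by $\cD$ and $\xi$. By Lemma \ref{lem-free}, $f$ has law $p^\xi_\Lambda$.

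Fix $x\in\Lambda$ and let $r=\lfloor\dist(x,\Z^2\setminus\Lambda)/4\rfloor$. We may assume that $r\geq12$. By Lemma \ref{lem-thin}, $W$ meets $Q_{2r}(x)$ with probability at most $Ce^{-cr}$. If it does not, then by Theorem \ref{thm-strict} the set $I$ meets $Q_r(x)$ with conditional probability at most $Ce^{-cr}$. By (\ref{eq-tame}), $x$ fails to be $r$-tame in the construction of $f'$ with probability at most $Ce^{-cr}$. If none of these three events occurs, the proof of Lemma \ref{lem-local} gives $f(x)=f'(x)$. This completes the proof of Theorem \ref{thm-main}.

\section{Proof of Theorem \ref{thm-dynamics}}\label{sec-dynamics}

Theorem \ref{thm-main} confines disagreements to the vicinity of the boundary. We need to know that they do not travel far along it.

\begin{lemma}\label{lem-strong}
There is an absolute constant $C_1$ such that the following holds. If $R$ is a rectangle, and $\xi$ and $\xi'$ differ at a single vertex $z$, then $p_R^\xi$ and $p_R^{\xi'}$ can be coupled with at most $C_1$ disagreements in expectation.
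\end{lemma}

\begin{proof}
Fix a large constant $M$, and then a much larger constant $j_0$. Let $\Gamma_j$ be the set of vertices of $R$ at distance exactly $j^2$ from $z$. Call $j\geq j_0$ {\em usable} if no line containing a side of $Q_{j^2}(z)$ is within distance $j$ of a parallel line containing a side of $R$. All but at most $16$ of the integers $j\geq j_0$ are usable.

Let $j$ be usable, and suppose that both colourings have been revealed on $R\cap Q_{i^2}(z)$ for some $0\leq i<j$. Let $\Lambda$ be the rest of $R$, and let $\nu$ and $\nu'$ be the two conditional laws on $\Lambda$. We claim that they can be coupled to agree on $\Gamma_j$ with probability at least an absolute $\delta>0$.

Let $\Delta$ be the set of vertices of $\Gamma_j$ at distance more than $M$ from $\Z^2\setminus R$. The set $\Gamma_j$ consists of at most four straight segments, each at distance at least $j$ from the revealed region and from the sides of $R$ parallel to it. So $|\Gamma_j\setminus\Delta|\leq8M$, and by Theorem \ref{thm-main} the marginals of $\nu$ and $\nu'$ on $\Delta$ are at total variation distance at most
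$$
C\left(e^{-cM}+j^2e^{-cj}\right)\leq1/2.
$$

Extend each colouring $\alpha$ of $\Delta$ greedily to a colouring $\alpha^+$ of $\Gamma_j$, so that each vertex of $\Gamma_j\setminus\Delta$ differs in colour from its neighbours in $\Gamma_j$ and outside $R$. Each such vertex has only two neighbours of these kinds, and neither is $z$. Its other two neighbours each lie in a $2\times2$ square contained in $\Lambda\setminus\Gamma_j$, because $j$ is usable.

Given a colouring of $\Lambda$ that equals $\alpha$ on $\Delta$, overwrite it with $\alpha^+$ on $\Gamma_j$, and then recolour these squares in turn using (\ref{eq-repair}). The resulting colouring has no new monochromatic edge, and only a fixed set of at most $72M$ vertices is affected. Hence
$$
\nu\left(f|_{\Gamma_j}=\alpha^+\right)\geq4^{-72M}\,\nu\left(f|_\Delta=\alpha\right),
$$
and the same holds for $\nu'$. The claim follows, with $\delta=4^{-72M}/2$.

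Now go through the usable $j$ in increasing order. At each one, couple the colours on $\Gamma_j$ as above, and then reveal the rest of $R\cap Q_{j^2}(z)$ in each colouring. At the first $j$ for which the colourings agree on $\Gamma_j$, their conditional laws on $R\setminus Q_{j^2}(z)$ coincide, and we take them to be equal there. This $j$ has an exponential tail, and the number of disagreements is at most $(2j^2+1)^2$.
\end{proof}

By Lemma \ref{lem-energy}, the $L$-block dynamics is defined on all colourings of $R$, proper or not. It has $p_R^\xi$ as a stationary distribution, and it chooses from at most $L^2N$ boxes.

Consider two colourings that differ at a single vertex $z$, and update the same box in both. At least $(L-1)^2$ of the available boxes contain $z$, and these remove the disagreement. At most $4L$ boxes are adjacent to $z$ without containing it, and by Lemma \ref{lem-strong} each of these adds at most $C_1$ disagreements in expectation. The remaining boxes add none.

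Choose $L$ so that $(L-1)^2-4LC_1\geq L^2/2$. Then the expected number of disagreements after one step is at most $1-1/(2N)$. By path coupling \cite{BD}, any two copies of the chain can be coupled so that after $k$ steps the expected number of disagreements is at most $N(1-1/(2N))^k$. Starting one copy from $p_R^\xi$ gives Theorem \ref{thm-dynamics}.

\end{document}
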